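# The longest shortest fence in higher dimensions, and best constants in Poincaré inequalities for convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$. We prove that every convex body in $\mathbb R^n$ has a volume-halving hyperplane section no larger than the equatorial section of the ball of the same volume. Only the ball is extremal, and the inequality is stable with the optimal exponent. This solves Pólya's "longest shortest fence" problem in all dimensions $n\ge3$. Flat cuts suffice, which is false in the plane. It follows that, among convex bodies of given volume, the ball alone has the smallest constant in each $BV$ Poincaré–Sobolev inequality.

## 1. Introduction

There are two basic extremal problems for the best constant in the $L^p$ Poincaré inequality on a convex domain.

The first asks how large the constant can be for a given diameter. It was solved by Payne and Weinberger [PW] for $p=2$, by Acosta and Durán [AD] for $p=1$, by Esposito, Nitsch and Trombetti [ENT] for $p\ge2$, and in [FNT, V] for all $p>1$.

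The second asks how small the constant can be for a given volume. The ball is optimal for $p=2$ by the Szegő–Weinberger theorem [W], and for $p=\infty$ by [EKNT]. For $p=1$ this is a fencing problem going back to Pólya [P]: which convex body of given volume is hardest to cut into two parts of equal volume?

The following was known about the fencing problem.

* In the plane, Pólya [P] and Cianchi [C1] treated centrally symmetric sets. Esposito, Ferone, Kawohl, Nitsch and Trombetti [EFKNT] proved that the disc is the unique answer among all planar convex sets.
* Santaló asked whether the disc is still the answer when only straight cuts are allowed [CFG, A26]. It is not: the answer is the Auerbach triangle [FP, EFKNT].
* For $n\ge3$, optimality of the ball is the half-volume case of the convex body isoperimetric conjecture [B+]. For centrally symmetric bodies it follows by averaging over central sections. To my knowledge the general case was open in every dimension $n\ge3$. See [MSS] for recent work on the associated Neumann–Cheeger constant.

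Let $B$ be the unit ball and $\omega_n=|B|$. For a convex body $K$, let $K^*$ be a ball of the same volume, and let
$$\mathcal A(K)=\min_z\frac{|K\triangle(K^*+z)|}{|K|}.$$

**Theorem 1.** *Let $n\ge3$ and let $K\subset\mathbb R^n$ be a convex body. There is a hyperplane $H$ dividing $K$ into two parts of equal volume such that*
$$\mathcal H^{n-1}(K\cap H)\le\omega_{n-1}\Big(\frac{|K|}{\omega_n}\Big)^{\frac{n-1}n}\Big(1-\frac cn\,\mathcal A(K)^2\Big),$$
*where $c>0$ is an absolute constant.*

For $1\le q\le n/(n-1)$, let $C_q(K)$ and $C'_q(K)$ be the best constants in
$$\|u-\bar u\|_{L^q(K)}\le C_q\,|Du|(K),\qquad \inf_{t\in\mathbb R}\|u-t\|_{L^q(K)}\le C_q'\,|Du|(K).$$
Here $u\in BV$, $\bar u$ is its mean, and variations and perimeters are taken in the interior of $K$. Let
$$I_q(K)=\inf\big\{\mathrm{Per}(E;K)\,|E|^{-1/q}:\ E\subset K,\ 0<|E|\le|K|/2\big\}.$$

**Corollary 2.** *If $n\ge3$ and the convex body $K$ is not a ball, then for all $1\le q\le n/(n-1)$,*
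$$C_q(K)>C_q(K^*),\qquad C'_q(K)>C'_q(K^*),\qquad I_q(K)<I_q(K^*).$$
*Moreover, the least relative perimeter of a subset of half the volume is strictly smaller in $K$ than in $K^*$.*

Since $I_1$ is the first nontrivial Neumann eigenvalue of the $1$-Laplacian, this includes the Szegő–Weinberger inequality for $p=1$ on convex bodies. We make no claim about other values of $p$ or other volume fractions.

**Method.** Halving hyperplanes need not share a point. We compare them with the hyperplanes through a well-chosen origin, using Brunn's concavity principle. On average, the sections through the origin fall short of the ball's by a deficit $\delta$. The gain from moving them to halving position is bounded by a bilinear expression in the odd spherical harmonics of powers of the radial function.

For a small cubic perturbation of the ball, this expression is asymptotic to $6\delta/(n^2-1)$. The factor is below $1$ exactly when $n\ge3$. The work is to make the comparison global. All decimal constants that enter definitions below are exact.

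## 2. Sections of a convex body

Write $\mathbb E$ for the uniform average on $S=S^{n-1}$, and $\|\cdot\|$ for the corresponding $L^2$ norm. Write $F_k$ for the component of $F$ in the spherical harmonics of degree $k$. Put
$$\alpha=\frac{n-1}n,\qquad h=\mathbb E|\xi_1|=\frac{2\omega_{n-1}}{n\omega_n},\qquad (a)_k=a(a+1)\cdots(a+k-1).$$

Assume $|K|=\omega_n$ and $0\in\operatorname{int}K$. The radial function $\rho$ of $K$ satisfies $\mathbb E\rho^n=1$. Define
$$\delta=1-\mathbb E\rho^{n-1}=\mathbb E\,D(\rho),\qquad D(r)=\alpha r^n-r^{n-1}+\tfrac1n .$$
By the AM–GM inequality,
$$nD(r)-(r^{n/2}-1)^2=(n-2)r^n+2r^{n/2}-nr^{n-1}\ge0.$$
Hence $\delta\ge0$, and the Cauchy–Schwarz inequality gives
$$\mathcal A(K)\le\mathbb E|\rho^n-1|\le2\sqrt{n\delta}.\tag{2.1}$$

For $\theta\in S$, let
$$A_\theta(t)=\mathcal H^{n-1}(K\cap\{x\cdot\theta=t\})/\omega_{n-1}.$$
Let $M(\theta)$ be the value of $A_\theta$ at the halving hyperplane. This is a continuous function of $\theta$. By Brunn's theorem, $A_\theta^{1/(n-1)}$ is concave on its support. We may therefore define
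$$A(\theta)=A_\theta(0),\qquad b(\theta)=\frac1{nh}\lim_{t\to0}\frac{A_\theta(t)-A_\theta(-t)}{2t},\qquad \mu(\theta)=\mathbb E_\xi\big[\rho(\xi)^n\operatorname{sgn}(\xi\cdot\theta)\big].$$

In Sections 3–5 we prove:
$$\text{if } M\ge1 \text{ on } S,\text{ then } K \text{ is a ball.}\tag{R}$$
Section 6 extracts Theorem 1 from the same estimates.

**Lemma 3.** *At every point of $S$,*
$$1-|\mu|\le(A/M)^{1/\alpha}\le1+|\mu|,\tag{2.2}$$
$$\mu b\ge\alpha A^{2-1/\alpha}\big(M^{1/\alpha}-A^{1/\alpha}\big).\tag{2.3}$$

*Proof.* Let $v(t)$ be the fraction of the volume of $K$ in $\{x\cdot\theta\le t\}$. Then $v'=\frac{nh}2A_\theta$ and $v(0)=(1-\mu)/2$. Define $J$ on $(0,1)$ by $J(v(t))=A_\theta(t)^{1/\alpha}$. For one-sided derivatives,
$$J'(v(t))=\tfrac2h\big(A_\theta^{1/(n-1)}\big)'(t).$$
So $J$ is positive and concave, with $J(1/2)=M^{1/\alpha}$.

It follows that $J(v)/v$ is nonincreasing and $J(v)/(1-v)$ is nondecreasing. This gives (2.2). The number $\frac2\alpha A^{1/\alpha-2}b$ is a supergradient of $J$ at $v(0)$. Evaluating the supporting line at $1/2$ gives (2.3). ∎

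**Lemma 4.** *We have $\mathbb EA=1-\delta$. The functions $\mu$ and $b$ are odd, and for odd $k$,*
$$\mu_k=h_k\,(\rho^n)_k,\qquad b_k=\frac{n-1}{n(n-2)h}\,p_k\,(\rho^{n-2})_k,$$
*where*
$$h_1=h,\quad h_{k+2}=-\frac k{k+n}h_k,\qquad p_1=1,\quad p_{k+2}=-\frac{k+2}{k+n-2}p_k.$$

*Proof.* Let $\mathcal P_k$ be the Gegenbauer polynomial for $S^{n-1}$, normalized by $\mathcal P_k(1)=1$. Its explicit coefficients give $\mathcal P_k'(0)=p_k$ for odd $k$. Its differential equation gives
$$\int_0^1\mathcal P_k(t)(1-t^2)^{(n-3)/2}\,dt=\frac{p_k}{k(k+n-2)}.$$
The Funk–Hecke formula now yields the expression for $\mu_k$.

For a harmonic $Y$ of degree $k$ and $|t|<\min\rho$, Funk–Hecke and polar coordinates give
$$\mathbb E_\theta[A_\theta(t)Y(\theta)]=(n-1)\,\mathbb E_\xi\Big[Y(\xi)\int_{|t|}^{\rho(\xi)}\mathcal P_k(t/r)\,(1-t^2/r^2)^{\frac{n-3}2}\,r^{n-2}dr\Big].$$
Taking $k=0$ and $t=0$ gives $\mathbb EA=1-\delta$.

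For odd $k$, take the symmetric difference quotient at $t=0$. On the right, the integrand is dominated by $Cr^{n-3}$. On the left, the quotients are uniformly bounded by Brunn concavity. Passing to the limit gives the expression for $b_k$. ∎

## 3. Proof of (R) in dimension three

Assume $M\ge1$ and put the origin at the centroid of $K$. The classical inequalities of Grünbaum [G] and Minkowski–Radon state that
$$|\mu|\le1-2(3/4)^3=5/32,\qquad \rho(\xi)\le3\rho(-\xi).\tag{3.1}$$

Let $t(v)$ be the inverse of the function $v(t)$ in Lemma 3. Then $\int_0^1t(v)\,dv=0$ and $t'=\frac43J^{-2/3}$. Concavity gives $J(v)\ge2\min(v,1-v)M^{3/2}$. Therefore
$$\max_{x\in K}x\cdot\theta=\int_0^1v\,t'(v)\,dv\le\frac4{3M}\int_0^{1/2}(2v)^{-2/3}dv=\frac2{M(\theta)}.\tag{3.2}$$
Thus $\rho\le2$, and consequently $M\le4$.

**Step 1: an inequality between harmonics.** Write $A=Mr^2$ with $r>0$. By (2.2), $|r^3-1|\le|\mu|$. By (2.3),
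$$A+\mu b\ge\Lambda(M,r):=Mr^2-\tfrac23M^2r(r^3-1).$$
Since $r^3-1\le5/32$, the function $\Lambda(\cdot,r)$ is nondecreasing on $[0,24/5]$. Also
$$\Lambda(1,r)=1-\frac{2r^2+4r+3}{3(r^2+r+1)^2}\,(r^3-1)^2 .$$
The fraction decreases in $r$. At $r=0.9449<(27/32)^{1/3}$ it is less than $\kappa:=0.355$. Hence
$$1-A\le\mu b+\kappa\mu^2.\tag{3.3}$$

Let $e$ and $g$ be the even and odd parts of $\rho$. The odd parts of $\rho^3$ and $\rho^4/4$ are
$$f=g(3e^2+g^2),\qquad m=ge(e^2+g^2).$$
The centroid condition says that $m_1=0$. Averaging (3.3) and using Lemma 4, we get
$$\delta\le\sum_{k\text{ odd}}\mathbb E\big[T_kf_kg_k+\kappa h_k^2f_k^2\big],\qquad T_k=\tfrac43h_kp_k=\tfrac43k(k+1)h_k^2.\tag{3.4}$$
Here $h_1=\frac12$, $T_1=\frac23$ and $T_3=\frac14$, and $T_k$ decreases in $k$.

**Step 2: reduction to a pointwise inequality.** For all real $s,t$,
$$\tfrac14st+\tfrac\kappa{64}s^2\le(0.141s+0.48t)^2,\tag{3.5}$$
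$$\tfrac23st+\tfrac\kappa4s^2\le(0.141s+0.48t)^2+(0.5s+0.112t)^2.\tag{3.6}$$
Indeed, the differences are positive definite, because
$$0.11464^2<4(0.014334)(0.2304),\qquad 0.41931^2<4(0.181131)(0.242944).$$

For $k\ge3$ we have $64h_k^2\le4T_k\le1$. By (3.5), the $k$th term of (3.4) is then at most $\|0.141f_k+0.48g_k\|^2$. For $k=1$ we use (3.6) and $m_1=0$. Parseval's identity gives
$$\delta\le\|0.141f+0.48g\|^2+\|0.5f+0.112g-1.196m\|^2.$$

On the other hand,
$$\delta=\mathbb E[D(e)+(2e-1)g^2],\qquad D(e)=\tfrac13(e-1)^2(2e+1).$$
Define
$$X=0.48+0.141(3e^2+u),\qquad Y=0.112+0.5(3e^2+u)-1.196e(e^2+u),$$
$$P(e,u)=2e-1-X^2-Y^2 .$$
We have shown that
$$\mathbb E\big[D(e)+g^2P(e,g^2)\big]\le0.\tag{3.7}$$

By (3.1) and (3.2), $|g|\le\min(e/2,\,2-e)$. The next lemma shows that the integrand in (3.7) is positive unless $(e,g)=(1,0)$. Hence $\rho\equiv1$, which proves (R) for $n=3$.

**Lemma 5.** *We have $P(1,0)>0$. If $0<e<2$ and $0<u\le\min(e/2,2-e)^2$, then $D(e)/u+P(e,u)>0$.*

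*Proof.* Put $G=4D(e)/e^2$.

*Case 1: $e\le3/4$.* The function $G+2e-1=\frac{14}3e-5+\frac4{3e^2}$ decreases on this interval, so it exceeds $0.87$. Also $0<X<0.74$. Since $Y$ is affine in $u$, checking $u=0$ and $u=e^2/4$ gives $0<Y<0.5$. Thus $X^2+Y^2<0.8$, and $D/u\ge G$ finishes this case.

*Case 2: $3/4\le e\le4/3$.* Write $u=\tau e^2/4$ with $0<\tau\le1$. Put $P_0=P(e,0)$ and $P_1=P(e,e^2/4)$. Since $P$ is concave in $u$, it suffices to prove
$$G+\tau(1-\tau)P_0+\tau^2P_1>0.\tag{3.8}$$
With $x=e-1$, we have exactly
$$\begin{aligned}
P_0={}&0.011535+0.96134x-0.088182x^2-2.176132x^3\\&-5.945169x^4-4.994496x^5-1.430416x^6,\\
P_1={}&0.0611229375+0.87792775x-1.840863375x^2-7.18059225x^3\\&-12.0822430625x^4-8.5514x^5-2.235025x^6.
\end{aligned}$$
In particular $P(1,0)>0$.

Suppose first that $0\le x\le1/3$. Then $G\ge\frac{11}4x^2$. The polynomials $P_0$ and $P_1+\frac{11}4x^2$ are positive at $0$, and each has exactly one sign change in its coefficients. At $x=1/3$ they exceed $0.14$ and $0.001$ respectively. By Descartes' rule both are positive on $[0,1/3]$, and (3.8) follows.

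Now suppose $x=-s$ with $0\le s\le1/4$. Then
$$P_0\ge0.0115-0.96134s-0.0882s^2+0.689s^3\ge0.0115-0.965s.$$
Write $P_1=0.0611229375-1.05s+sW(s)$, where $W$ is a quintic. We have $W'''<0$ on $[0,\frac14]$, and
$$W''(\tfrac14)>1.9,\qquad W'(\tfrac14)<-0.02,\qquad W(\tfrac14)>0.003.$$
Taylor's formula at $\frac14$ gives $W>0$ on $[0,\frac14]$. So $P_1\ge0.061-1.05s$.

Finally, $G\ge4s^2+\frac{16}3s^3$ and $s^3\ge\frac15\tau s^2-\frac1{100}\tau^2s$. The left side of (3.8) is therefore at least
$$(4+1.06\tau)s^2-\tau(0.965+0.139\tau)s+\tau(0.0115+0.0495\tau).$$
The discriminant of this quadratic in $s$ is
$$-\tau\,(0.184-0.090465\tau-0.05839\tau^2-0.019321\tau^3)<0.$$

*Case 3: $e=\frac43+x$ with $0\le x<\frac23$.* Here $X$ is positive and increasing in $u$, while $Y$ is negative and decreasing in $u$. So it suffices to take $u=(\frac23-x)^2$. Then
$$X\le1.29467+0.94x+0.564x^2,\qquad |Y|\le0.54282+1.45067x+2.784x^2+2.392x^3.$$
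It follows that
$$X^2+Y^2\le1.971+4.01x+7.5x^2+16(x^3+x^4+x^5+x^6).$$
On the other hand,
$$\begin{aligned}2e-1+\frac{D(e)}u&=\frac53+2x+\frac{\frac{11}{36}+2x+\frac{15}4x^2+\frac32x^3}{(1-\frac32x)^2}\\&\ge1.972+4.9x+11x^2+30\sum_{j\ge3}x^j.\end{aligned}$$
Comparing coefficients completes the proof. ∎

## 4. Proof of (R) in dimensions $n\ge4$

Put $d=n-1$ and $\beta_n=nh^2$. We have $\beta_n/\beta_{n+2}=1+\frac1{n(n+2)}$ and $\beta_n\to2/\pi$. Also $\beta_3=3/4$ and $\beta_4<3/4$. Since $\sum_{j\ge0}\frac1{(n+2j)(n+2j+2)}=\frac1{2n}$, it follows that
$$\frac2\pi\Big(1+\frac1{2n}\Big)\le\beta_n\le\frac34.\tag{4.1}$$

**Lemma 6.** *For $n\ge4$, $\ \|b\|^2\le\frac\pi4\big(1-(1-\delta)^4\big)$.*

*Proof.* We use Lieb's sharp Hardy–Littlewood–Sobolev inequality on $S^d$ [L] in its spectral form [Be]. For $1<p\le2$ and $a=d(1-1/p)$, it states that
$$\sum_{k\ge0}\gamma_k\|F_k\|^2\le(\mathbb E|F|^p)^{2/p},\qquad \gamma_k=\frac{(a)_k}{(d-a)_k}.$$
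Take $F=\rho^{n-2}$ and $p=n/(n-2)$. The right side is $1$, and $\gamma_1=2/(n-2)$. Cauchy–Schwarz gives $\mathbb EF\ge(1-\delta)^2$.

With $\varepsilon=\frac12-\frac2n$,
$$\frac{\gamma_{k+2}}{\gamma_k}=\frac{(k+2+\varepsilon)^2-\frac14}{(k+n-2-\varepsilon)^2-\frac14}\ge\Big(\frac{k+2}{k+n-2}\Big)^2.$$
For $n=4$ both sides equal $1$. For $n\ge5$ the inequality holds because $\varepsilon\ge0.1$. Thus $p_k^2\le\gamma_k/\gamma_1$ for odd $k$, and Lemma 4 gives
$$\|b\|^2\le\frac{(n-1)^2}{2n(n-2)\beta_n}\big(1-(1-\delta)^4\big).$$
Now apply (4.1) and $\frac{(n-1)^2}{n(n-2)}\le1+\frac1{2n}$. ∎

**Lemma 7.** *If $n\ge4$ and $M\ge1$, then (2.2) and (2.3) imply*
$$1-A\le\tfrac18b^2+\tfrac{24}7\alpha\mu^2.$$

*Proof.* We may assume $A<1$. Write $A=(1-x)^\alpha$, so that $0<x\le|\mu|$ by (2.2). If $x\ge0.4$, then $1-A\le x\le\frac{24}7\alpha x^2$.

Let $x\le0.4$. For $0\le\gamma\le1$, the binomial series gives
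$$1-(1-x)^\gamma\le\gamma x+\gamma(1-\gamma)\sum_{j\ge2}\frac{x^j}j\le\gamma x+0.7\gamma(1-\gamma)x^2.$$
By (2.3), $\mu b\ge\alpha x(1-x)^{1-2/n}$. Applying the preceding bound with $\gamma=\alpha$ and with $\gamma=1-2/n$, we get
$$1-A-\mu b\le\alpha x^2\Big[\frac{0.7}n+\Big(1-\frac2n\Big)\Big(1+\frac{0.56}n\Big)\Big].$$
Now use $\mu b\le\frac18b^2+2\mu^2$. The bracket plus $2/\alpha$ is at most $3+1.26/n+1.55/n^2$, which is less than $24/7$. ∎

The last ingredient is proved in Section 5.

**Proposition 8.** *Let $n\ge4$, and let $g\in L^2(S)$ satisfy $\|g\|=1$ and $g_1=0$. Put $U(\xi)=\mathbb E_\theta[g(\theta)\operatorname{sgn}(\xi\cdot\theta)]$. Then $U^2\le1-\frac2\pi-\frac1{\pi n}$, and*
$$\mathbb E(1-zU)^{-d}\le\exp(dz^2/25)\qquad(0\le z\le5/4).$$

**Proof of (R).** Put the origin at a minimizer of $x_0\mapsto\int_K|x-x_0|\,dx$. Then $\int_Kx/|x|\,dx=0$. So the origin is interior to $K$ and $(\rho^n)_1=0$, which gives $\mu_1=0$. Set
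$$y=\|\mu\|,\qquad L=-\alpha^{-1}\log(1-\delta)\ge\delta.$$

*Step 1: a lower bound for $L$.* If $y>0$, apply Proposition 8 to $g=\mu/y$. Then $\mathbb E[\rho^nU]=y$, and the pointwise bound on $U$ gives
$$y\le\frac{n-1}{n+1}=\frac\alpha{2-\alpha}.$$
By Hölder's inequality,
$$1-\delta\le\big(\mathbb E[\rho^n(1-zU)]\big)^\alpha\big(\mathbb E(1-zU)^{-d}\big)^{1/n}.$$
Therefore
$$L\ge-\log(1-zy)-z^2/25\qquad(0\le z\le5/4).\tag{4.2}$$
This also holds when $y=0$.

*Step 2: $y$ and $\delta$ are small.* We claim that
$$1-\delta=\mathbb EA\ge\mathbb E(1-|\mu|)^\alpha\ge(1-y)^\alpha.\tag{4.3}$$
The first inequality follows from (2.2). For the second, assume $y>0$ and consider on $[0,1]$ the function
$$\phi(x)=(1-x)^\alpha-(1-y)^\alpha+\frac{\alpha(x^2-y^2)}{2y(1-y)^{1-\alpha}}.$$
Its derivative has the sign of $x(1-x)^{1-\alpha}-y(1-y)^{1-\alpha}$. So $\phi$ decreases to $\phi(y)=0$, then increases, then decreases. Also $\phi(1)\ge0$, because $y\le\alpha/(2-\alpha)$. Thus $\phi\ge0$, and $\mathbb E\phi(|\mu|)\ge0$ proves (4.3).

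Combining (4.3) with (4.2) at $z=5/4$ gives $1-y\le(1-\frac54y)\exp(1/16)$. Hence $y<0.1951$. By (4.3), $\delta\le y$. From now on we use only $y\le0.196$ and $\delta\le0.2$.

*Step 3: an upper bound for $L$.* Lemmas 6 and 7 give
$$\delta-\frac\pi{32}\big(1-(1-\delta)^4\big)\le\frac{24}7\alpha y^2.\tag{4.4}$$
For $\delta\le0.2$, the left side is at least $(1-\frac\pi8)(\delta+0.8\delta^2)\ge(1-\frac\pi8)\alpha L$. Thus
$$L\le5.65\,y^2.\tag{4.5}$$

*Step 4: conclusion.* We show that
$$L\ge5.67\,y^2.\tag{4.6}$$
If $y\le0.1$, take $z=12.5y$ in (4.2) to get $L\ge6.25y^2$. If $0.1\le y\le0.196$, take $z=5/4$. The function
$$-\log(1-\tfrac54y)-\tfrac1{16}-5.67y^2$$
is concave on this interval. At the two endpoints it exceeds $0.014$ and $0.0007$ respectively. This proves (4.6).

Together, (4.5) and (4.6) force $y=L=0$. So $\delta=0$ and $K$ is a ball. ∎

## 5. Proof of Proposition 8

**Moment bounds.** For $0\le c\le\frac1{\pi n}$, put
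$$H_c(t)=\tfrac2\pi(\arcsin t-t)-ct.$$
By (4.1) we can choose $\lambda$ with $2\lambda h-\lambda^2/n=\frac2\pi+c$. The functions $\Phi_\xi(\theta)=\operatorname{sgn}(\xi\cdot\theta)-\lambda\,\xi\cdot\theta$ then satisfy
$$\langle\Phi_\xi,\Phi_{\xi'}\rangle=H_c(\xi\cdot\xi'),\qquad U(\xi)=\langle g,\Phi_\xi\rangle .$$
In particular $U^2\le H_c(1)$. Taking $c=1/(\pi n)$ proves the first assertion.

Next, $U^j$ is the image of the unit vector $g^{\otimes j}$ under the operator
$$\mathcal T:L^2(S^j)\to L^2(S),\qquad \mathcal TF(\xi)=\langle F,\Phi_\xi^{\otimes j}\rangle,$$
where $S^j$ here denotes the $j$-fold product of $S$. The kernel of $\mathcal T\mathcal T^*$ is $H_c(\xi\cdot\xi')^j$. Schur's test gives
$$\mathbb EU^{2j}\le\mathbb E|H_c(t)|^j,\qquad t=|\xi_1|.\tag{5.1}$$
The multipliers in Lemma 4 also give $\mathbb EU^2\le h_3^2=h^2/(n+1)^2$. Since $U$ is odd,
$$Z(z):=\mathbb E(1-zU)^{-d}=\sum_{j\ge0}\frac{(d)_{2j}}{(2j)!}\,z^{2j}\,\mathbb EU^{2j}.\tag{5.2}$$

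**A change of variable.** Put $w=1-\sqrt{1-t^2}$. Its density is proportional to $w^{-1/2}(1-w)^{d-1}(2-w)^{-1/2}$. The function $(1-w)^{1/4}(2-w)^{-1/2}$ is decreasing. Hence $w$ is stochastically dominated by a variable $V$ with law $\mathrm{Beta}(\frac12,d-\frac14)$.

We have
$$H_0(t)=w^{3/2}\cdot\frac2\pi\int_0^1\sqrt{\frac r{2-rw}}\,dr.$$
The factor multiplying $w^{3/2}$ is convex in $w$, with endpoint values $\frac{2\sqrt2}{3\pi}<0.301$ and $1-\frac2\pi<0.364$. Also $t=\sqrt w\sqrt{2-w}$, and $\sqrt{2-w}$ is concave. Therefore
$$H_0(t)\le w^{3/2}(0.301+0.063w),\qquad t\ge\sqrt w\,(1.414-0.414w).\tag{5.3}$$

### The case $4\le n\le24$

Take $c=1/(\pi n)$. Then
$$-H_c(t)\le ct-\frac{t^3}{3\pi}\le\nu:=\frac2{3\pi}n^{-3/2}.$$
With $x=\sqrt w$, (5.3) gives
$$\frac{H_c(t)}{w^2}\le0.063+\frac{0.301+0.414c}x-\frac{1.414c}{x^3}\le s_n:=0.063+\frac23\sqrt{\frac{(0.301+0.414c)^3}{4.242\,c}}.$$
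The numbers $s_n$ increase with $n$. By (5.1),
$$\mathbb EU^{2j}\le\nu^j+s_n^j\,\mathbb EV^{2j}=\nu^j+s_n^j\frac{(1/2)_{2j}}{(d+1/4)_{2j}}.$$

We bound $(Z(5/4)-1)/d$ by three contributions.

* By (4.1), the term $j=1$ contributes at most
$$\mathrm I=\frac{75}{128(n+1)^2}.$$
* For the terms $\nu^j$ with $j\ge2$, note that $\frac{25}{16}\nu\le\frac13n^{-3/2}$. The ratio of consecutive terms is at most $(n+3)(n+4)/(90n^{3/2})$, which is less than $1/11$ for $4\le n\le24$. These terms contribute at most
$$\mathrm{II}=\frac{11}{10}\cdot\frac{(n+1)(n+2)}{216n^2}.$$
* For the remaining terms, use $(d)_{2j}/(d+\frac14)_{2j}\le d/(d+\frac14)$. If $\frac54\sqrt{s_n}\le r<1$, they contribute at most
$$\mathrm{III}=\frac1{n-3/4}\Big[\frac{(1-r)^{-1/2}+(1+r)^{-1/2}}2-1-\frac38r^2\Big].$$

For fixed $r$, all three bounds decrease in $n$. In each row below, $r$ is checked at the largest $n$. The bounds are evaluated at the smallest $n$ and rounded up.

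| $n$ | $r$ | I | II | III | sum |
|---|---|---|---|---|---|
| 4 | 0.67 | 0.0235 | 0.0096 | 0.0274 | 0.0605 |
| 5–7 | 0.73 | 0.0163 | 0.0086 | 0.0336 | 0.0585 |
| 8–15 | 0.836 | 0.0073 | 0.0072 | 0.0472 | 0.0617 |
| 16–24 | 0.92 | 0.0021 | 0.0061 | 0.0533 | 0.0615 |

Thus $Z(5/4)\le1+d/16$. By (5.2), $Z$ is convex as a function of $z^2$. Hence $Z(z)\le1+dz^2/25$ for $0\le z\le5/4$.

### The case $n\ge25$

We first show that
$$\sqrt{H_0(t)}\le\tfrac58w+\tfrac18\sqrt{w(1-w)}.\tag{5.4}$$
By (5.3), with $x=\sqrt w$, it suffices to prove
$$1+24x^2+10x\sqrt{1-x^2}-19.264x-4.032x^3\ge0.$$
For $x\le2/3$, use $\sqrt{1-x^2}\ge1-0.5777x^2$. The left side is then at least
$$(1-x/2)(1-8.764x+19.618x^2)>0.$$
For $2/3\le x\le1$, use $\sqrt{1-x^2}\ge1-x^2$. The left side is then at least $x(24x-9.264-14.032x^2)>0$. This proves (5.4).

Let $\Gamma_1,\Gamma_2$ be independent Gamma variables of unit scale, with shapes $\frac12$ and $d-\frac14$. Put $\Gamma=\Gamma_1+\Gamma_2$. We may take $V=\Gamma_1/\Gamma$. It is independent of $\Gamma$, and $\mathbb E\Gamma^{2j}\ge(d)_{2j}$.

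Since $H_0$ increases with $w$, (5.1), (5.2) and (5.4) give
$$\begin{aligned}Z(z)&\le\mathbb E\cosh\Big(\frac{5z}8\Gamma_1+\frac z8\sqrt{\Gamma_1\Gamma_2}\Big)\\&\le2\,\mathbb E\Big[\cosh\Big(\frac{5z}8\Gamma_1\Big)\cosh\Big(\frac z8\sqrt{\Gamma_1\Gamma_2}\Big)\Big]-1.\end{aligned}$$
Write $\Gamma_1$ as half the square of a standard Gaussian variable. Integrate first in that variable and then in $\Gamma_2$. After enlarging the exponent $d-\frac14$ to $d$, we obtain
$$Z(z)\le N_d(z):=\sum_\pm\Big(1\pm\frac{5z}8\Big)^{-1/2}\Big(1-\frac{z^2}{256(1\pm5z/8)}\Big)^{-d}-1.$$

For $z\le5/4$,
$$-\log\Big(1-\frac{z^2}{256(1\pm5z/8)}\Big)\le\frac{z^2}{56-z^2}\le\frac{z^2}{50}.$$
So $(N_d+1)\exp(-dz^2/50)$ is nonincreasing in $d$. The desired inequality $N_d\le\exp(dz^2/25)$ says that this quantity is at most $2\cosh(dz^2/50)$, which is nondecreasing in $d$. It therefore suffices to treat $d=24$.

The function $N_{24}$ is a power series in $z^2$ with nonnegative coefficients, so it is convex in $z^2$. Direct evaluation gives
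$$N_{24}(0)=1,\qquad N_{24}(1)<1.94,\qquad N_{24}(5/4)<4.04.$$
For $z\le1$, convexity gives $N_{24}(z)\le1+0.96z^2\le\exp(0.96z^2)$.

The tangent line to $\tau\mapsto\exp(0.96\tau)$ at $\tau=25/16$ exceeds $2.06$ at $\tau=1$ and $4.48$ at $\tau=25/16$. By convexity, $N_{24}$ lies below this line for $1\le z^2\le25/16$. Hence it lies below $\exp(0.96z^2)$ there too. ∎

## 6. Stability and Poincaré constants

**Proof of Theorem 1.** Scale so that $|K|=\omega_n$. By (R), $M_0:=\min M=1-\eta$ with $\eta\ge0$. By (2.1), it suffices to show that $\delta\le C\eta$ for some choice of origin.

Since $\delta\le1$, we may assume that $\eta$ is smaller than a suitable absolute constant. We choose the origin as before. All implied constants below are absolute.

*The case $n=3$.* Now (3.2) gives $\rho\le2/M_0$, so $M\le4/M_0^2\le24/5$. Hence
$$\Lambda(M,r)\ge\Lambda(M_0,r)\ge\Lambda(1,r)-O(\eta).$$
So (3.7) holds with $O(\eta)$ on the right side.

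By Lemma 5, the function $D(e)+g^2P(e,g^2)$ is positive on the compact set $\{|g|\le e/2,\ e+|g|\le2\}$, except at $(1,0)$. Near that point it is bounded below by a positive multiple of $(e-1)^2+g^2$, because $P(1,0)>0$. By compactness, such a lower bound holds on a fixed neighbourhood of the whole set.

For small $\eta$, this neighbourhood contains all values of $(e,g)$. Therefore
$$\delta\le C\,\mathbb E[(e-1)^2+g^2]=O(\eta).$$

*The case $n\ge4$.* Lemma 6, the bound $y\le\alpha/(2-\alpha)$ and (4.2) do not use the hypothesis $M\ge1$. Inequalities (2.2) and (2.3) remain valid when $(A,M,b)$ is replaced by $(A/M_0,\,M/M_0,\,b/M_0^2)$. Thus
$$1-\delta\ge M_0(1-y)^\alpha,\qquad 1-\frac{1-\delta}{M_0}\le\frac{\|b\|^2}{8M_0^4}+\frac{24}7\alpha y^2.$$
The first inequality and (4.2) give $y\le0.196$ and $\delta\le0.2$ for small $\eta$. So (4.6) still holds. The second gives (4.4), and hence (4.5), up to an error $O(\eta)$. We obtain
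$$5.67y^2\le L\le5.65y^2+O(\eta).$$
Thus $y^2=O(\eta)$ and $\delta\le L=O(\eta)$. ∎

**Optimality of the exponent.** Take $\rho=c_\varepsilon(1+\varepsilon Y)$, where $Y\neq0$ is a harmonic of degree three and $c_\varepsilon=1+O(\varepsilon^2)$ fixes the volume. For small $\varepsilon$ the body is convex, and $\mathcal A$ is of order $\varepsilon$.

Since $Y$ is odd, $A=1+O(\varepsilon^2)$. The halving hyperplanes lie at distance $O(\varepsilon)$ from the origin, and $A_\theta'(t)=O(\varepsilon+|t|)$ near $t=0$. Hence $M=1+O(\varepsilon^2)$. So the exponent $2$ in Theorem 1 cannot be lowered.

**Proof of Corollary 2.** Again let $|K|=\omega_n$. Cianchi [C2] proved that, for $q=n/(n-1)$, the constant $C_q(B)$ is attained by the indicator of a half-ball. With Hölder's inequality, this gives
$$C_q'(B)\le C_q(B)\le\frac{\omega_n^{1/q}}{2\omega_{n-1}}\qquad\Big(1\le q\le\frac n{n-1}\Big).$$

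Let $E\subset B$ with $|E|\le\omega_n/2$, and choose $E'\subset B\setminus E$ with $|E'|=|E|$. Testing against $1_E-1_{E'}$ shows that $\|1_E-t\|_q\ge\frac12(2|E|)^{1/q}$ for every $t$. Hence
$$I_q(B)\ge\omega_{n-1}(2/\omega_n)^{1/q}.$$
In particular, every subset of $B$ of half the volume has relative perimeter at least $\omega_{n-1}$.

If $K$ is not a ball, Theorem 1 gives $E\subset K$ with $|E|=\omega_n/2$ and $\mathrm{Per}(E;K)<\omega_{n-1}$. For this set, $\inf_t\|1_E-t\|_q=\frac12\omega_n^{1/q}$. Therefore
$$C_q(K)\ge C_q'(K)>\frac{\omega_n^{1/q}}{2\omega_{n-1}},\qquad I_q(K)<\omega_{n-1}(2/\omega_n)^{1/q}.\qquad∎$$
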